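\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\MS}{\operatorname{MS}}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theo}{{\sc Theorem}}
\newtheorem{lem}{{\sc Lemma}}[section]
\newtheorem{prop}[lem]{{\sc Proposition}}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\title[Localization and first integrals]{Exponential localization of eigenfunctions and first integrals for typical analytic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for almost every real-analytic metric, in any dimension, Laplace and Dirichlet-to-Neumann eigenfunctions can be exponentially small on part of the cosphere bundle only if the geodesic flow has a conservation law. More precisely, the analytic microsupport of every sequence of eigenfunctions is the zero set of a Lipschitz first integral. For almost every analytic metric of negative curvature it follows that every eigenfunction has mass at least $e^{-o(\lambda)}$ on every open set, that vanishing orders are $o(\lambda)$, and that complex zeros equidistribute with no exceptional subsequence. In the Steklov problem with such a boundary, the first-order interior decay rate of Galkowski and Toth is attained near every boundary point by the full sequence of eigenfunctions.
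\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed, connected, real-analytic Riemannian manifold of dimension $n\ge2$. We treat two operators $P$ on $M$ together. The first is $P=-\Delta_g$, of order $m=2$. The second is the Dirichlet-to-Neumann operator $P=\mathcal D$, of order $m=1$, when $M$ is the boundary of a compact analytic manifold $(\Omega,g)$. We consider real eigenfunctions
$$P\phi_j=\lambda_j^m\phi_j,\qquad \|\phi_j\|_{L^2(M)}=1,\qquad\lambda_j\to\infty .$$
When $P=\mathcal D$, the harmonic extensions $\widetilde\phi_j$ are the Steklov eigenfunctions.

Galkowski and Toth \cite{GT19} proved that the FBI transform of $\phi_j$ has Gaussian decay off the cosphere bundle $S^*M$. They deduced the bound
\begin{equation}\label{GT}
|\widetilde\phi_j(x)|\le C\lambda_j^Ce^{-\lambda_j(t-Ct^2)},\qquad t=\operatorname{dist}(x,M)\ll1,
\end{equation}
which answers a question of Hislop and Lutzer \cite{HL01}. Such decay reflects the conservation of energy. In quantum integrable systems the other conserved quantities produce exponential decay on parts of $S^*M$ as well \cite{GT20}. We ask whether anything other than a conservation law can make an eigenfunction exponentially small.

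The general lower bounds do not see the dynamics. For the Laplacian one has $\|\phi_j\|_{L^2(\omega)}\ge e^{-C\lambda_j}$ on open sets $\omega$, and vanishing order $O(\lambda_j)$ \cite{DF88}. For Steklov eigenfunctions there are lower bounds in $L^2$ over entire hypersurfaces parallel to $M$ \cite{GT23}. If the geodesic flow is ergodic, Zelditch \cite{Zel07} determined the exponential growth of the complexified eigenfunctions and the distribution of their zeros, after discarding a subsequence of density zero. Hezari's improved vanishing bounds in negative curvature \cite{Hez18} have the same restriction. On Anosov surfaces it can be removed from Zelditch's theorem, by the uniform lower bounds of Dyatlov, Jin and Nonnenmacher \cite{DJ18,DJN22}. In higher dimensions there are entropy bounds \cite{AN07} and results on supports of semiclassical measures on locally symmetric spaces \cite{ADM,KM}. To our knowledge, they do not exclude exponential decay on a small open set in variable negative curvature.

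We answer the question for almost every metric, in the following sense. For a real analytic function $f$ on $M$, put $g_f=e^{2f}g$. In the Steklov case, extend $g_f$ to $\Omega$ as $c^{4/(n-1)}g$, where $c$ is the harmonic extension of $e^{(n-1)f/2}$. Let $P_f$ be the operator of $g_f$. Fix an analytic embedding $M\subset(-R,R)^N\subset\R^N$ and let
\begin{equation}\label{random}
f(x)=\sum_{\gamma\in\mathbb N^N}X_\gamma\,(x/R)^\gamma ,
\end{equation}
where the $X_\gamma$ are independent, identically distributed, integrable, and have a density of bounded variation. They may be Gaussian, or uniform on an arbitrarily small interval. Almost surely $g_f$ is analytic. The metric $g$ is arbitrary, and $f$ is chosen once, independently of the eigenvalue. In the theorems, $P$, $\phi_j$, $S^*M$ and the geodesic flow $\Theta^t$ are those of $g_f$. A \emph{first integral} is a $\Theta^t$-invariant function on $S^*M$. We write $M^\C_\tau$ for the Grauert tube of small radius $\tau$, and $\varrho(\exp_x(i\xi))=|\xi|_{g_f}$ for its radius function.

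\begin{theo}\label{thm1}
For almost every $f$ the following holds. If every Lipschitz first integral is constant, for example if $(M,g_f)$ has negative curvature, then:

\noindent{\rm(i)} For every nonempty open $\omega\subset M$ and $\kappa>0$ there is $\lambda_0$ such that
$$\|u\|_{L^2(M)}\le e^{\kappa\lambda}\big(\|(P-\lambda^m)u\|_{L^2(M)}+\|u\|_{L^2(\omega)}\big),\qquad u\in H^m(M),\ \lambda\ge\lambda_0 .$$
In particular $\|\phi_j\|_{L^2(\omega)}=e^{-o(\lambda_j)}$, and the maximal vanishing order of $\phi_j$ is $o(\lambda_j)$.

\noindent{\rm(ii)} For every sequence of eigenfunctions, the holomorphic extensions satisfy
$$\frac1{\lambda_j}\log|\phi_j^\C|\to\varrho\ \text{ in }L^1_{loc}(M^\C_\tau),\qquad \frac1{\lambda_j}[\phi_j^\C=0]\to\frac i\pi\partial\bar\partial\varrho\ \text{ as currents}.$$

\noindent{\rm(iii)} In the Steklov case, let $x_t$ be the point at depth $t$ on the normal from any $x_0\in M$. For each $\e\in(0,1)$ and all sufficiently small $t>0$,
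$$\liminf_{j\to\infty}\frac1{\lambda_j}\log\sup_{B(x_t,\e t)}|\widetilde\phi_j|\ge-(1+\e)t .$$
\end{theo}

Part (ii) is the conclusion of \cite{Zel07} with no exceptional subsequence. Part (iii) says that \eqref{GT} is sharp to first order near every boundary point, along every sequence of eigenfunctions.

\subsection{Examples}
\subsubsection{Negative curvature} Let $(M,g)$ be negatively curved and let the $X_\gamma$ be uniform on $[-\e,\e]$, with $\e$ small. Every $g_f$ is then negatively curved, so its geodesic flow has a dense orbit. Hence (i)--(iii) hold with probability one.

\subsubsection{The sphere and the ball} The spherical harmonics $\Re(x_1+ix_2)^k$ are also Steklov eigenfunctions of the ball. They are exponentially small off a great circle, and (i)--(iii) all fail. Angular momentum is a nonconstant first integral.

\subsubsection{Cat maps} Some quantized hyperbolic automorphisms of tori of dimension at least four have eigenfunctions concentrated on proper invariant subtori \cite{Kel10}. Thus hyperbolicity alone does not prevent localization in higher dimensions.

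\subsection{Microlocal estimates}
Identify covectors on $M$ with tangent vectors in $\R^N$ by the Euclidean metric, whose norm and volume we denote by $|\cdot|$ and $dx$. With $h=\lambda^{-1}$ and $\beta=(\beta_x,\beta_\xi)\in T^*M$, we use the FBI transform
$$Tu(\beta)=\int_Mu\,\overline{E_\beta}\,dx,\qquad E_\beta(x)=e^{(i\beta_\xi\cdot(x-\beta_x)-|x-\beta_x|^2)/h}.$$
The \emph{microsupport} $\MS(u)$ of a sequence $u=(u_j)$, with $h=h_j\to0$, is the complement of the set of points near which $Tu_j=O(e^{-c/h_j})$ for some $c>0$. For eigenfunctions it is a nonempty closed invariant subset of $S^*M$. Our main result makes no assumption on the dynamics.

\begin{theo}\label{thm2}
For almost every $f$, the microsupport of every sequence of eigenfunctions is the zero set of a nonnegative Lipschitz first integral.
\end{theo}

In particular, the microsupport is Lyapunov stable. Also, if it meets the closure of an orbit, then it contains that closure. So in a mixed system it contains every transitive component that it touches.

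There is a quantitative version. Define a pseudodistance on $S^*M$ by
$$L(\alpha,\beta)=\sup\{F(\beta)-F(\alpha):\ F\text{ is a $1$-Lipschitz first integral}\}.$$
This is the quantity underlying strong chain recurrence; see Fathi and Pageault \cite{FP15}. It plays the role of an Agmon distance in a lower bound. We call a metric \emph{Zoll} if $\Theta^t=\mathrm{Id}$ for some $t>0$.

\begin{theo}\label{thm3}
For almost every $f$ such that $g_f$ is not Zoll, there is $C>0$ with the following property. Let $\alpha,\beta\in S^*M$ and $\kappa>CL(\alpha,\beta)$. Let $u_j$ be real and $L^2$-normalized, with
$$\|(P-\lambda_j^m)u_j\|_{L^2}\le e^{-\kappa\lambda_j},\qquad\lambda_j\to\infty,\qquad\alpha\in\MS(u).$$
Then for every neighbourhood $O\subset T^*M$ of $\beta$ we have $\sup_O|Tu_j|>e^{-\kappa\lambda_j}$ for infinitely many $j$.
\end{theo}

\begin{rem}
These results concern the exponential scale, and give no lower bound for semiclassical measures. We do not know whether Theorem \ref{thm1} holds for every negatively curved analytic metric. Whether typical metrics with $n\ge3$ have only constant Lipschitz first integrals is a weak form of the quasi-ergodic hypothesis, which we do not address.
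\end{rem}

\subsection{Sketch of the proof of Theorem \ref{thm3}}
The law of $f$ is almost unchanged by adding a localized perturbation of frequency $\delta/h$ and size $e^{-C\delta/h}$. This perturbation deflects a part of an eigenfunction through an angle $\delta$, and the deflected wave follows a geodesic with no further exponential loss. The least total deflection needed to go from $\alpha$ to $\beta$ is a Lipschitz first integral as a function of $\beta$. It is therefore at most $CL(\alpha,\beta)$.

The main difficulty is that eigenvalues may be arbitrarily close together, so one cannot follow a single eigenfunction under the perturbation. We take instead a net in an entire spectral cluster. The cluster has dimension $o(h^{1-n})$, so the net has $e^{o(h^{-n})}$ points. A Titchmarsh-type lemma for microsupports shows that each deflection excites at least $ch^{1-n}$ independent channels. The probability that all of them are too small is at most $e^{-ch^{-n}}$, which beats the net.

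The comparison of a net with small-ball probabilities is modelled on no-gaps delocalization for random matrices \cite{RV16}. We separate successive deflections with the decoupling inequality used in \cite{CTV06}. Other kinds of random perturbation have been used to delocalize eigenfunctions in \cite{CG18,IV}.

\subsection{Outline of the paper}
Section \ref{s:micro} contains the microlocal lemmas. Section \ref{s:chains} relates chains of deflections to $L$. Theorems \ref{thm2} and \ref{thm3} are proved in Section \ref{s:random}, and Theorem \ref{thm1} in Section \ref{s:lower}.

\section{Microsupports, products and beams}\label{s:micro}

In this section and the next, $g$ is any fixed analytic metric. We write $\pi:T^*M\to M$ for the projection and $\MS(u)_x=\MS(u)\cap T^*_xM$. Put
$$p=|\xi|_g^m,\quad Q=h^mP-1,\quad U(s)=e^{-isQ/mh},\quad\Pi=\mathbf 1_{[-h^2,h^2]}(Q),\quad G=Q^{-1}(1-\Pi).$$
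Thus $\|G\|\le h^{-2}$. A quantity is \emph{negligible} if it is $O(e^{-c/h})$ for some $c>0$.

\subsection{Background}
A \emph{packet} centred at $\beta$ is a function $qe^{i\varphi/h}$, cut off near $\beta_x$, with the following properties. The functions $q$ and $\varphi$ are holomorphic in a fixed complex neighbourhood of $\beta_x$, and $|q|\le h^{-C}$ there. Moreover $\varphi(\beta_x)\in\R$, $d\varphi(\beta_x)=\beta_\xi$, and $\Im\varphi\ge c|x-\beta_x|^2$ on $M$. In analytic coordinates near $\beta_x$, a packet $e_\beta$ satisfies
\begin{equation}\label{packet}
|e_\beta(x-iy)|\le h^{-C}\exp\big((\beta_\xi\cdot y+C|y|^2-c|x-\beta_x|^2)/h\big).
\end{equation}
A family $u$ is \emph{tame} if $|u|\le h^{-C}$ on $M$ and $u$ extends holomorphically to a fixed complex neighbourhood of $M$ with $|u|\le e^{C/h}$.

Both operators $P$ are analytic pseudodifferential operators; for $\mathcal D$ see \cite{SU16}. We use the following standard facts. They are uniform for centres in compact sets.

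\smallskip
\noindent(A1) Packets whose centres are a fixed distance apart have negligible inner product. In the definition of $\MS$ one may replace $E_\beta$ by any analytic family of packets with elliptic classical analytic amplitude, and the supremum norm by the $L^2$ norm in $\beta$. A tame $u$ equals $\int_{|\beta_\xi|\le C}Tu(\beta)e_\beta\,d\beta$ up to a negligible error, for suitable packets $e_\beta$. See \cite{Sj82,Sj96}.

\smallskip
\noindent(A2) Let $\beta_\xi\ne0$. Up to errors negligible in every Sobolev norm, $h^mP$ maps a packet centred at $\beta$ to a packet with the same phase, and multiplies its principal amplitude by $p(x,d\varphi)$. For bounded $s$, $U(s)E_\beta$ is in the same sense a packet centred at $\exp(sH_p/m)\beta$. Off the zero section, $\MS(u)\subset\MS(Qu)\cup S^*M$. Eigenfunctions with $|\lambda-h^{-1}|\le1$ have flow-invariant microsupport contained in $S^*M$. See \cite{Sj82,Mar02} and \cite[\S\S2,4]{GT19}.

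\smallskip
\noindent(A3) A family is tame if and only if $\|u\|\le h^{-C}$ and $\|e^{cP^{1/m}}u\|\le e^{C/h}$ for some $c,C>0$. Also $|\phi_j^\C|\le C\lambda_j^Ce^{\lambda_j\varrho}$ on $M_\tau^\C$. See \cite{BdM78,Zel07,Zel15}. Hence tameness is preserved by products and by $h^mP$, $U(s)$, $\Pi$ and $G$.

\smallskip
\noindent(A4) If $g$ is not Zoll, its periodic geodesics have measure zero, by analyticity. Therefore $\operatorname{rank}\Pi=o(h^{1-n})$, by \cite{DG75}.

\subsection{Products}
Let $u$ be a tame sequence. The two-constants theorem gives $h\log|u|\le C|\Im z|+o(1)$. Along a subsequence, $h\log|u|$ converges in $L^1_{loc}$ to a plurisubharmonic function $\Phi_u\le C|\Im z|$, or locally uniformly to $\Phi_u\equiv-\infty$. By Hartogs' lemma, a continuous upper bound for $\Phi_u$ on a compact set is an upper bound for $h\log|u|$ there, up to $o(1)$; see \cite[\S3.2]{Ho94}. We work along such a subsequence, in coordinates centred at a point $x_0\in M$.

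\begin{lem}\label{indicator}
{\rm(i)} Let $e\in\R^n$ and $\theta\in\R$. If $\Phi_u(x-ise)\le\theta s$ for all small real $x$ and small $s\ge0$, then $\MS(u)_{x_0}\subset\{\xi\cdot e\le\theta\}$.

{\rm(ii)} If $\MS(u)_{x_0}$ lies in a compact convex set with support function $H$, then for every $\e>0$ we have $\Phi_u(x-iy)\le H(y)+\e|y|$ near $0$.
\end{lem}

\begin{proof}
(i) Let $\beta$ be near $(x_0,\xi)$, where $\xi\cdot e>\theta$. In the integral $Tu(\beta)$, deform the contour to $x-is\chi(x)e$, where $0\le\chi\le1$ has small support and equals $1$ near $0$. By \eqref{packet}, $h$ times the logarithm of the modulus of the integrand is at most
$$-(\beta_\xi\cdot e-\theta)s\chi+Cs^2\chi^2-c|x-\beta_x|^2+o(1).$$
For small fixed $s$ this is uniformly negative.

(ii) In the inversion formula of (A1), keep only those $\beta$ with $\beta_x$ close to $x_0$ and $\beta_\xi$ within $\e/2$ of the convex set. By \eqref{packet}, this part obeys the required bound. The remainder is holomorphic and $O(e^{C/h})$ near $0$, and negligible at real points near $0$. By the two-constants theorem it is negligible in a complex neighbourhood of $0$.
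\end{proof}

The next lemma is a local semiclassical form of Titchmarsh's convolution theorem. Let $\mathbb B$ be the closed $g$-unit ball of $T^*_{x_0}M$.

\begin{lem}\label{product}
Let $v,w$ be tame sequences for which $\Phi_v$ and $\Phi_w$ exist. Suppose that $\MS(v)_{x_0}\subset\mathbb B$, $\MS(w)_{x_0}\subset\{\eta\}$ and $\Phi_w(0)=0$. Then $\MS(vw)_{x_0}\subset\mathbb B+\eta$. If $\xi\in\MS(v)_{x_0}$ and $|\xi|_g=1$, then $\xi+\eta\in\MS(vw)_{x_0}$.
\end{lem}

\begin{proof}
We have $\Phi_{vw}=\Phi_v+\Phi_w$, so the inclusion follows from Lemma \ref{indicator}.

Suppose that $\xi+\eta\notin\MS(vw)_{x_0}$, and let $e$ be the vector $g$-dual to $\xi$. Since $\mathbb B$ is strictly convex, $\MS(vw)_{x_0}-\eta$ lies in a compact convex set whose support function satisfies $H(e)<1$. Write $\Phi^t(z)=t^{-1}\Phi(tz)$ and let $t\to0$. By Lemma \ref{indicator}(ii), locally uniformly,
$$\Phi_w^t(x-iy)\le\eta\cdot y+o(1),\qquad\Phi^t_{vw}(x-iy)\le H(y)+\eta\cdot y+o(1).$$
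Since $\Phi_w^t(0)=0$, the sub-mean value inequality gives $\Phi^t_w\to\eta\cdot y$ in $L^1_{loc}$. Hence $\Phi_v^t\le H(y)$ up to an error that tends to zero in $L^1_{loc}$. Averaging over small balls gives $\Phi^t_v\le H(y)+o(1)$ locally uniformly.

For real $|x|\le1$, consider the subharmonic function $\Phi_v^t(x+\zeta e)+H(e)\Im\zeta$ on the half-disc $|\zeta|<1$, $\Im\zeta<0$. It is at most $0$ on the diameter and at most $o(1)$ on the arc. The harmonic measure of the arc at $-is$ is $O(s)$, so $\Phi_v^t(x-ise)\le(H(e)+o(1))s$ for $0\le s\le1$. Fix $t$ small. Lemma \ref{indicator}(i) then gives $\xi\notin\MS(v)_{x_0}$, a contradiction.
\end{proof}

\subsection{Beams}
Let $y'=(x_0,\eta)\in S^*M$ and $T_-<0<T_+$. Assume that $\pi\Theta^ty'\ne x_0$ for $t\in[T_-,T_+]\setminus\{0\}$. For small $r>0$, choose $\chi\in C_c^\infty(B(y',r);[0,1])$ equal to $1$ near $y'$, and set
$$Ju=h^{-3n/2}\int\chi(\beta)\langle u,E_\beta\rangle E_\beta\,d\beta,\qquad\mathcal B_ru=\int_{T_-}^{T_+}U(s)Ju\,ds .$$
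Then
\begin{equation}\label{ends}
Q\mathcal B_ru=imh\,(U(T_+)-U(T_-))Ju.
\end{equation}
Let $\|u\|=1$. By (A2), up to a negligible error, $\mathcal B_ru$ is a polynomially bounded superposition of packets centred within $Cr$ of the segment $\{\Theta^ty':T_-\le t\le T_+\}$. The same holds for $Q\mathcal B_ru$, with centres within $Cr$ of the endpoints. Both functions are tame. All these bounds are uniform as $r\to0$.

\begin{lem}\label{beams}
Suppose that $g$ is not Zoll. For each small $r$ and all sufficiently small $h$ there is a subspace $\Sigma\subset L^2(M)$ with $\dim\Sigma\ge c_rh^{1-n}$ such that
$$\Pi\mathcal B_ru=0,\qquad\|\mathcal B_ru\|_{L^2(B(x_0,r))}\ge h^2\|u\|,\qquad u\in\Sigma .$$
\end{lem}

\begin{proof}
Let $K=\mathbf 1_{B(x_0,r)}\mathcal B_r$. The operator $J$ is a semiclassical pseudodifferential operator, elliptic at $y'$, with $0\le J\le C$ and trace $O(h^{-n})$. So $K$ is uniformly bounded and has trace norm $O(h^{-n})$.

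Let $\beta$ be close to $y'$, with $|p(\beta)-1|\le h^{1/2}$. We have $\|E_\beta\|\asymp h^{n/4}$ and $JE_\beta=j(\beta)E_\beta+O_{L^2}(h^{1/2+n/4})$, where $j(\beta)\asymp1$. The integral $\int U(s)E_\beta\,ds$ is a Gaussian beam. By stationary phase in $s$, its modulus is at least $ch^{1/2}$ at points near $x_0$ within $h^{1/2}$ of the geodesic of $\beta$. Only small $s$ contribute there, because the segment does not return to $x_0$. Hence $\|KE_\beta\|^2\ge c_rh^{(n+1)/2}$, and
$$\|K\|_{HS}^2\ge c\operatorname{tr}(K^*KJ)=c\,h^{-3n/2}\int\chi(\beta)\|KE_\beta\|^2d\beta\ge c_rh^{1-n}.$$
The singular values of $K$ below $h^2$ contribute $O(h^{2-n})$ to $\|K\|_{HS}^2$. So at least $c_rh^{1-n}$ singular values exceed $h^2$. Intersect the span of the corresponding singular vectors with $\ker\Pi\mathcal B_r$, and use (A4).
\end{proof}

\section{Chains of deflections}\label{s:chains}

We will not be able to choose whether a deflected wave is detected forwards or backwards along its geodesic. The following definition allows both.

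A \emph{chain} from $\alpha\in S^*M$ consists of numbers $\delta_1,\dots,\delta_k>0$ and finite sets $Y_0=\{\alpha\},Y_1,\dots,Y_k\subset S^*M$ with pairwise disjoint projections to $M$. For each $1\le j\le k$ and each $y=(x,\xi)\in Y_{j-1}$, we require a point $y'=(x,\eta)\in S^*M$ and times $T_-<0<T_+$ such that
\begin{itemize}
\item $0<|\xi-\eta|<\delta_j$, and both endpoints $\Theta^{T_\pm}y'$ belong to $Y_j$;
\item the arc $\{\pi\Theta^ty':T_-\le t\le T_+\}$ avoids $\pi(Y_0\cup\dots\cup Y_{j-2})$, and passes through $x$ only at $t=0$.
\end{itemize}
The \emph{cost} of the chain is $\sum_j\delta_j$. It \emph{ends in} a set $O$ if $Y_k\subset O$.

\begin{lem}\label{chain}
Suppose that $g$ is not Zoll. There is $C$ such that for all $\alpha,\beta\in S^*M$, all $\e>0$ and all neighbourhoods $O$ of $\beta$, some chain from $\alpha$ of cost less than $CL(\alpha,\beta)+\e$ ends in $O$.
\end{lem}

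\begin{proof}
Let $F(\beta)$ be the supremum, over open sets $O\ni\beta$, of the infimum of the costs of chains from $\alpha$ that end in $O$. Then $F(\alpha)=0$. It suffices to show that $F$ is a first integral, with a Lipschitz constant independent of $\alpha$.

Any chain can be prolonged with arbitrary directions $\eta\neq\xi$ and very small times $T_\pm$. Therefore
\begin{equation}\label{kick}
F(x,\eta)\le F(x,\xi)+|\xi-\eta|.
\end{equation}

Next, suppose that a chain ends in an open set $O$, and let $t\in\R$. Call $y'\in S^*M$ \emph{regular} if it is recurrent in both time directions, and its geodesic avoids $\pi(Y_0\cup\dots\cup Y_k)$ and never returns to $\pi y'$. Almost every $y'$ is regular. Indeed, recurrence is Poincar\'e's theorem. The orbits passing over a given point fill a set of dimension $n<2n-1$. Finally, almost every geodesic is nonperiodic, and so has only countably many self-intersection times.

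By Fubini's theorem, there is a set $M'\subset M$ of full measure over which almost every direction is regular. Prolong the chain by a short step of arbitrarily small cost, so that it ends in $O\cap\pi^{-1}M'$. Then deflect each endpoint, by an arbitrarily small amount, to a regular point of $O$. The orbit of that point visits $\Theta^tO$ at arbitrarily large positive and negative times. So we may choose $T_\pm$ to obtain a chain ending in $\Theta^tO$. Thus $F\circ\Theta^t\le F$ for every $t$, and $F$ is invariant.

Finally, let $\beta,\beta'$ be close, and fix $t_0>0$ smaller than the injectivity radius. Join the base point of $\Theta^{-t_0}\beta$ to $\pi\beta'$ by the minimizing geodesic. Its initial and final directions differ from $\Theta^{-t_0}\beta$ and $\beta'$ by $O(\operatorname{dist}(\beta,\beta'))$. Invariance and \eqref{kick} give $F(\beta')\le F(\beta)+C\operatorname{dist}(\beta,\beta')$. As $S^*M$ is connected, $F$ is finite and Lipschitz.
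\end{proof}

\section{Random perturbations: Proof of Theorems \ref{thm2} and \ref{thm3}}\label{s:random}

For open sets $O_0,O_1\Subset T^*M$, numbers $\e,\kappa>0$ and $\ell\in\mathbb N$, we define the set $\mathcal S_\ell$ of \emph{bad} conformal factors. A function $f\in C^\infty(M;\R)$ is bad if there are $\lambda\in[\ell,\ell+1]$ and a real normalized $u$ with
\begin{equation}\label{bad}
\|(P_f-\lambda^m)u\|\le e^{-\kappa\ell},\qquad\sup_{O_0}|Tu|\ge e^{-\e\ell},\qquad\sup_{O_1}|Tu|\le e^{-\kappa\ell}.
\end{equation}
Here $T$ is taken at $h=\lambda^{-1}$. By elliptic regularity, $\mathcal S_\ell$ is closed.

\subsection{An auxiliary perturbation}
Given $\delta_1,\dots,\delta_k>0$ and compact sets $Z_j\subset\{0<|\beta_\xi|<\delta_j\}$, define
$$B_{j,\beta}(x)=e^{\ell(i\beta_\xi\cdot(x-\beta_x)-\delta_j|x-\beta_x|^2)},\qquad b_j=\int_{Z_j}\Re B_{j,\beta}\,d\mathcal N_j(\beta)+\int_{Z_j}\Im B_{j,\beta}\,d\mathcal N'_j(\beta),$$
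where $\mathcal N_j,\mathcal N_j'$ are independent real white noises. Each $b_j$ is a Gaussian random entire function, real on $\R^N$. On the polydisc of radius $3R$ we have $|B_{j,\beta}|\le e^{(C_0-1)\delta_j\ell}$, where $C_0>1$ depends only on $N$ and $R$. Put
\begin{equation}\label{noise}
b=\sum_{j=1}^ke^{-C_0\delta_j\ell}\,b_j .
\end{equation}
Let $\|\cdot\|_*$ be the supremum norm on the polydisc of radius $2R$. Computing the mean square of the $L^2$ norm on the larger polydisc gives
\begin{equation}\label{small}
\EE\|b\|_*\le Ce^{-c\ell}.
\end{equation}
We call $(O_0,O_1,\e,\kappa,(\delta_j),(Z_j))$ the \emph{data}. We take the numbers to be rational, the $O_i$ from a countable base, and the $Z_j$ to be finite unions of closures of basic sets. There are then only countably many data.

\begin{prop}\label{main}
Fix an analytic $f$ such that $g_f$ is not Zoll. Suppose that a chain for $g_f$ from $\alpha$, with rational $\delta_j$, ends in $O_1$, and let $\kappa>C_0\sum_j\delta_j$. Then one can choose $Z_j$, $O_0\ni\alpha$ and $\e>0$ so that, for all large $\ell$,
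$$\PP_b(f+b\in\mathcal S_\ell)\le e^{-\ell}.$$
\end{prop}

We prove this in the next three subsections, writing $P=P_f$ and taking $h^{-1}\in[\ell,\ell+1]$. Constants may depend on $f$ and on the chain.

\subsection{The perturbation series}
Choose open neighbourhoods $\omega_j\subset M$ of $\pi Y_{j-1}$, for $1\le j\le k$. We take their closures to be disjoint from each other and from $\pi Y_k$, and $\overline\omega_j$ to be disjoint from the arcs of all later steps. Choose $Z_j\subset\pi^{-1}\omega_j$ containing in its interior all the points $(x,\xi-\eta)$ of step $j$.

Fix a large Sobolev index $\sigma$. Call $b_j$ \emph{moderate} if
\begin{equation}\label{moderate}
\|b_j\|_*\le e^{C\ell},\qquad\|b_j\|_{H^\sigma}\le\ell^C,\qquad\|b_j\|_{H^\sigma(M\setminus\overline\omega_j)}+\|Pb_j\|_{H^\sigma(M\setminus\overline\omega_j)}\le e^{-c\ell}.
\end{equation}
The packets $B_{j,\beta}$ satisfy such bounds, by (A2). For suitable $c$ and $C$, Gaussian tail estimates show that all the $b_j$ are moderate except with probability $O(e^{-2\ell})$.

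Put $a=(n-m)/2\ge0$. For both operators, the conformal change of metric gives
$$P_{f+b}\,u=e^{-(m+a)b}\big(P-e^{-ab}(Pe^{ab})\big)(e^{ab}u).$$
For $\mathcal D$, this holds because, when $c>0$ is harmonic, $v$ is harmonic for $c^{4/(n-1)}g$ exactly when $cv$ is harmonic for $g$. Thus $h^mP_{f+b}u=u$ is equivalent to
$$Q\psi=W(b)\psi,\qquad\psi=e^{ab}u,\qquad W(b)=e^{mb}-1+h^me^{-ab}(Pe^{ab}).$$
The multiplier $W(b)$ satisfies $W(0)=0$ and $DW(0)=A$, where $A=m+ah^mP$.

For real $\psi_0\in\operatorname{Ran}\Pi$ with $\|\psi_0\|\le2$, set
$$\Psi(b)=(1-GW(b))^{-1}\psi_0,\qquad u(b)=e^{-ab}\Psi(b).$$
These are uniformly bounded holomorphic maps from $\{\|b\|_{H^\sigma}<h^3\}$ to $L^2$, and
\begin{equation}\label{Psi}
Q\Psi(b)=Q\psi_0+(1-\Pi)W(b)\Psi(b).
\end{equation}

Let $d_j=b_j^1-b_j^0$, where all the $b_j^0,b_j^1$ are independent and distributed as $b_j$. Then $d_j$ has the law of $\sqrt2\,b_j$. We call $d_j$ moderate if $d_j/2$ is. For $S\subset\{1,\dots,k\}$ put
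$$v_S=D^{|S|}\Psi(0)[d_i:i\in S],\qquad v_j=v_{\{1,\dots,j\}},\qquad v_0=\psi_0 .$$
If the $d_i$ are moderate, these functions are real and uniformly tame, by (A3). The mixed derivatives of $W$ at $0$ in two or more of the directions $d_i$ are then negligible, by \eqref{moderate} and the disjointness of the $\overline\omega_i$. Differentiating \eqref{Psi}, we find for $j\ge1$
\begin{equation}\label{Born}
Qv_j=(1-\Pi)\sum_{i\le j}(Ad_i)\,v_{\{1,\dots,j\}\setminus\{i\}}+O_{L^2}(e^{-c/h}).
\end{equation}

\subsection{One deflection}
Let $\mathcal A_j(\e)$ be the event that $|Tv_j|\ge e^{-\e/h}$ at some point within distance $\e$ of $Y_j$.

\begin{lem}\label{step}
Let $1\le j\le k$ and $\e_j>0$. There are $\e_{j-1},c>0$ such that for small $h$, uniformly in $\psi_0$,
$$\PP\big(d_1,\dots,d_j\text{ are moderate},\ \mathcal A_{j-1}(\e_{j-1})\text{ holds},\ \mathcal A_j(\e_j)\text{ fails}\big)\le e^{-ch^{-n}}.$$
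\end{lem}

\begin{proof}
We will take $\e_{j-1}=r$ with $r$ small. Condition on moderate $d_1,\dots,d_{j-1}$ for which $\mathcal A_{j-1}(r)$ holds, say near $y=(x_0,\xi)\in Y_{j-1}$. There are finitely many possibilities for $y$. Let $y'=(x_0,\eta)$ and $T_\pm$ be given by the chain, and let $\Sigma$ be given by Lemma \ref{beams}. Consider the real-linear functional
$$\mathcal X(u)=\Re\langle(Ad_j)v_{j-1},\mathcal B_ru\rangle,\qquad u\in\Sigma .$$
As a function of $d_j$, it is a centred Gaussian vector.

\smallskip
\emph{Step 1: $\mathcal X$ is small on the event in question.} Let $u\in\Sigma$ be a unit vector and $w=\mathcal B_ru$. Pair \eqref{Born} with $w$. We have $\Pi w=0$. For $i<j$, the function $w$ is negligible on $\overline\omega_i$ and $Ad_i$ is negligible off it. So, when $d_j$ is moderate,
$$\langle(Ad_j)v_{j-1},w\rangle=\langle v_j,Qw\rangle+O(e^{-c/h}).$$
By \eqref{ends}, for small $r$ the function $Qw$ is a superposition of packets centred within $\e_j/2$ of $Y_j$, up to a negligible error. If $\mathcal A_j(\e_j)$ fails, (A1) shows that $\langle v_j,Qw\rangle$ is negligible. Hence there are $r_0,c_1>0$ such that
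\begin{equation}\label{ball}
|\mathcal X(u)|\le e^{-2c_1/h}\|u\|,\qquad u\in\Sigma,
\end{equation}
whenever $r\le r_0$. It is essential that $c_1$ does not depend on $r$.

\smallskip
\emph{Step 2: the variance.} We claim that for all sufficiently small $r$ and $h$,
\begin{equation}\label{var}
\operatorname{Var}\mathcal X(u)=2\int_{Z_j}\big|\langle v_{j-1}\Re\mathcal B_ru,AB_{j,\beta}\rangle\big|^2d\beta\ge e^{-2c_1/h}\|u\|^2,\qquad u\in\Sigma,
\end{equation}
uniformly in $\psi_0$ and in the conditioning. Suppose not. Then there are sequences $r\to0$, $h\to0$, $v=v_{j-1}$ and $w=\mathcal B_ru$, with $\|u\|=1$, for which the integral is negligible. By (A2), the $AB_{j,\beta}$ are packets with elliptic amplitude, since $m+ap>0$. So (A1) gives
\begin{equation}\label{absent}
\xi-\eta\notin\MS(vw+v\overline w)_{x_0}.
\end{equation}

The sequences $v$ and $w$ are tame. Pass to a subsequence along which $\Phi_v$, $\Phi_w$ and $\Phi_{\overline w}$ exist. The event $\mathcal A_{j-1}(r)$ holds near $y$ with $r\to0$, so $\xi\in\MS(v)_{x_0}$. By \eqref{Born} for $j-1$, near $x_0$ the function $Qv$ differs negligibly from a polynomially bounded element of $\operatorname{Ran}\Pi$. This is also true for $j=1$. By (A2), $\MS(v)_{x_0}\subset\mathbb B$. The arc passes through $x_0$ only once, so $\MS(w)_{x_0}\subset\{\eta\}$ and $\MS(\overline w)_{x_0}\subset\{-\eta\}$. Lemma \ref{beams} and Hartogs' lemma give $\Phi_w(0)=\Phi_{\overline w}(0)=0$.

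Lemma \ref{product} now yields $\xi-\eta\in\MS(v\overline w)_{x_0}$ and $\MS(vw)_{x_0}\subset\mathbb B+\eta$. Since $\xi\neq\eta$ are unit covectors, $|\xi-2\eta|_g>1$. So $\xi-\eta\notin\MS(vw)_{x_0}$. This contradicts \eqref{absent} and proves \eqref{var}.

\smallskip
\emph{Step 3.} Fix such an $r$. By \eqref{var}, in an orthonormal basis that diagonalizes the covariance, $\mathcal X$ has at least $c_rh^{1-n}$ independent Gaussian components. Each has standard deviation at least $e^{-c_1/h}$. The probability of \eqref{ball} is therefore at most $\exp(-c_1c_rh^{-n})$.
\end{proof}

\subsection{Proof of Proposition \ref{main}}
Fix $h$ and $\psi_0$. Let $\mathcal E=\mathcal E(b_1,\dots,b_k)$ be the event that all the $b_j$ are moderate and
$$\sup_{O_1}|Tu(b)|\le h^{-3}e^{-\kappa\ell},$$
with $b$ as in \eqref{noise}. Applying the Cauchy--Schwarz inequality once in each of the $k$ independent variables gives
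\begin{equation}\label{decouple}
\PP(\mathcal E)^{2^k}\le\PP\Big(\bigcap_{\iota\in\{0,1\}^k}\mathcal E(b_1^{\iota_1},\dots,b_k^{\iota_k})\Big).
\end{equation}
On the event on the right, all the $d_j$ are moderate. By Cauchy's estimates, the alternating sum of the $2^k$ values of $u(b)$ equals
$$e^{-C_0\ell\sum_j\delta_j}\big(D^ku(0)[d_1,\dots,d_k]+O_{L^2}(e^{-c/h})\big).$$
Since $\kappa>C_0\sum_j\delta_j$, the FBI transform of $D^ku(0)[d_1,\dots,d_k]$ is negligible on $O_1$. This derivative differs from $v_k$ by terms having some $d_i$ as a factor, and those terms are negligible near $\pi Y_k$. So $\mathcal A_k(\e_k)$ fails for some fixed $\e_k>0$.

Choose $\e_{k-1},\dots,\e_0$ in turn by Lemma \ref{step}. The condition $\mathcal A_0(\e_0)$ depends only on $h$ and $\psi_0$. When it holds, Lemma \ref{step} and \eqref{decouple} give
\begin{equation}\label{one}
\PP(\mathcal E)\le e^{-c\ell^n},
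\end{equation}
with $c>0$ independent of $h$ and $\psi_0$.

Now let $h^{-1}$ range over an $e^{-\kappa\ell}$-net of $[\ell,\ell+1]$. For each such $h$, let $\psi_0$ range over an $e^{-\kappa\ell}$-net of the real ball of radius $2$ in $\operatorname{Ran}\Pi$. By (A4), and since $n\ge2$, we need only $e^{o(\ell^n)}$ pairs $(h,\psi_0)$.

Suppose that the $b_j$ are moderate and $f+b\in\mathcal S_\ell$, with $\lambda$ and $u$ as in \eqref{bad}. Choose the point $h^{-1}$ of the net nearest to $\lambda$. This changes $Tu$ by $O(e^{-\kappa\ell})$ on $O_0\cup O_1$. The function $\psi=e^{ab}u$ satisfies $Q\psi=W(b)\psi+O(e^{-\kappa\ell})$, and so
$$\psi=\Pi\psi+GW(b)\psi+O(h^{-2}e^{-\kappa\ell}).$$
Choose the point $\psi_0$ of the net nearest to $\Pi\psi$. Then $u=u(b)+O(h^{-2}e^{-\kappa\ell})$, so $\mathcal E$ holds for the pair $(h,\psi_0)$. Also $u-\psi_0$ is negligible. Hence $\mathcal A_0(\e_0)$ holds, provided that $O_0\ni\alpha$ and $\e$ were chosen small enough. By \eqref{one},
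$$\PP_b(f+b\in\mathcal S_\ell)\le e^{o(\ell^n)}e^{-c\ell^n}+O(e^{-2\ell}).$$
This proves the proposition.\qed

\subsection{Proof of Theorem \ref{thm3}}
Let $\mu$ be the law of \eqref{random}. Adding a real entire function $b=\sum b_\gamma x^\gamma$ to $f$ translates $X_\gamma$ by $b_\gamma R^{|\gamma|}$. The density of $X_\gamma$ has bounded variation, so for every Borel set $\mathcal S$,
\begin{equation}\label{TV}
|\mu(\mathcal S-b)-\mu(\mathcal S)|\le C\sum_\gamma|b_\gamma|R^{|\gamma|}\le C\|b\|_* .
\end{equation}
Apart from the analyticity of $f$, this is the only property of $\mu$ that we use.

Fix the data, let $b$ be independent of $f$, and consider the Borel set
$$\mathcal S=\{f\in\mathcal S_\ell:\ \PP_b(f+b\in\mathcal S_\ell)\le e^{-\ell}\}.$$
Write $b=b'-b''$, where $b'$ and $b''$ are independent copies of $b/\sqrt2$. Using \eqref{small}, \eqref{TV} and the Cauchy--Schwarz inequality in $f$, we obtain
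\begin{align*}
e^{-\ell}\ge\PP(f\in\mathcal S,\ f+b\in\mathcal S)&\ge\PP(f+b''\in\mathcal S,\ f+b'\in\mathcal S)-Ce^{-c\ell}\\
&\ge\PP(f+b'\in\mathcal S)^2-Ce^{-c\ell}\ \ge\ \mu(\mathcal S)^2-C'e^{-c\ell}.
\end{align*}
So $\mu(\mathcal S)$ is summable in $\ell$. By the Borel--Cantelli lemma, almost every $f$ has the following property. For each choice of data and all large $\ell$,
\begin{equation}\label{BC}
\PP_b(f+b\in\mathcal S_\ell)\le e^{-\ell}\quad\Longrightarrow\quad f\notin\mathcal S_\ell .
\end{equation}

Fix such an $f$, with $g_f$ analytic and not Zoll. Let $\kappa>C_0CL(\alpha,\beta)$, with $C$ from Lemma \ref{chain}. We may decrease $\kappa$ slightly to make it rational. Choose a basic open set $O_1$ with $\beta\in O_1\subset O$. Lemma \ref{chain} gives a chain from $\alpha$ that ends in $O_1$ and has $C_0\sum_j\delta_j<\kappa$. We may take the $\delta_j$ rational. Complete the data by Proposition \ref{main}. Then \eqref{BC} shows that $f\notin\mathcal S_\ell$ for all large $\ell$.

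Since $\alpha\in\MS(u)$, infinitely many $u_j$ satisfy the first two conditions of \eqref{bad}, with $\ell=\lfloor\lambda_j\rfloor$. For all large such $j$, the third condition must fail. This is the assertion of the theorem.\qed

\subsection{Proof of Theorem \ref{thm2}}
Let $\mathcal K$ be the microsupport. If $\Theta^{t_0}=\mathrm{Id}$ with $t_0>0$, take $F=\int_0^{t_0}\operatorname{dist}(\Theta^t\cdot,\mathcal K)\,dt$. Otherwise take $F=\min_{\alpha\in\mathcal K}L(\alpha,\cdot)$. This is a nonnegative $1$-Lipschitz first integral that vanishes on $\mathcal K$. If $F(\beta)=0$, then $L(\alpha,\beta)=0$ for some $\alpha\in\mathcal K$. Theorem \ref{thm3} then applies with every $\kappa>0$, so $\beta\in\mathcal K$.\qed

\section{Lower bounds and complex zeros: Proof of Theorem \ref{thm1}}\label{s:lower}

Let $f$ be as in Theorems \ref{thm2} and \ref{thm3}, and assume that all Lipschitz first integrals are constant. Then $L\equiv0$, the metric is not Zoll, and every sequence of eigenfunctions has microsupport $S^*M$.

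\begin{proof}[Proof of {\rm(i)}]
Since $\kappa$ is arbitrary, it suffices to treat real $u$. If the estimate fails, there are normalized $u_j$ and $\lambda_j\to\infty$ for which both norms on the right are at most $e^{-\kappa\lambda_j}$. Any semiclassical measure of this sequence is a probability measure on $S^*M$, so $\MS(u)$ meets $S^*M$. On the other hand, $Tu_j$ is negligible over compact subsets of $\omega$. This contradicts Theorem \ref{thm3}, applied with a small enough exponent.

Suppose next that, along a subsequence, $\phi_j$ vanishes to order at least $c\lambda_j$ at points $x_j\to x$. By (A3) and the Schwarz lemma, $\sup_{B(x,r)}|\phi_j|\le e^{C\lambda_j}(Cr)^{c\lambda_j}$ for large $j$. For small $r$ this contradicts the estimate just proved.
\end{proof}

\begin{proof}[Proof of {\rm(ii)}]
Let $\Phi$ be the limit of a subsequence of $\lambda_j^{-1}\log|\phi_j^\C|$. By (A3), $\Phi\le\varrho$. For $\alpha\in S^*M$, let $\gamma_\alpha$ be the complexified geodesic, so that $\varrho(\gamma_\alpha(\zeta))=|\Im\zeta|$. Every point of $M^\C_\tau\setminus M$ has the form $\gamma_\alpha(-is_0)$ with $0<s_0<\tau$. Suppose that $\Phi<s_0$ at such a point.

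For $\alpha'$ near $\alpha$, the function $\Phi(\gamma_{\alpha'}(\zeta))+\Im\zeta$ is subharmonic and nonpositive on the strip $-\tau<\Im\zeta<0$. By upper semicontinuity, it is at most $-c$ on a fixed disc about $-is_0$. Comparison with the harmonic measure of that disc gives
$$\Phi(\gamma_{\alpha'}(-is))\le(1-2c')s,\qquad0<s<s_0,$$
for some $c'>0$. Let $e$ be the vector dual to $\alpha_\xi$. In coordinates, for $x$ near $\alpha_x$ and small $s>0$, the point $x-ise$ equals $\gamma_{\alpha'}(-is')$ with $\alpha'$ near $\alpha$ and $s'/s$ near $1$. Hence $\Phi(x-ise)\le(1-c')s$. By Lemma \ref{indicator}(i), $\alpha$ is not in the microsupport of the subsequence, a contradiction.

So every limit equals $\varrho$, and the full sequence converges. The statement about zeros follows from the Poincar\'e--Lelong formula.
\end{proof}

\begin{proof}[Proof of {\rm(iii)}]
Use Fermi coordinates $z=(z',\zeta)$ centred at $x_0$, where $\zeta$ is the depth. By (A3) and the Cauchy--Kovalevskaya theorem, $\widetilde\phi_j$ extends holomorphically to a fixed neighbourhood of $0$, with the bound $e^{C\lambda_j}$. By (A1) and (A2), up to a negligible error, $\phi_j$ is a superposition of packets centred arbitrarily close to $S^*M$. The harmonic extension of such a packet is, up to a negligible error, $qe^{i\varphi/h}$ with $q,\varphi$ holomorphic and $\partial_\zeta\varphi=i|\beta_\xi|_{g_f}$ at the centre; see \cite{SU16} and \cite[\S3]{GT19}.

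Argue as in Lemma \ref{indicator}(ii). Every limit $\Phi$ of $\lambda_j^{-1}\log|\widetilde\phi_j|$ in the complex domain then satisfies
$$\Phi(z)\le C|z|,\qquad\Phi(0,\zeta)\le-\Re\zeta+o(|\zeta|),$$
uniformly in $\Phi$. Part (i) and Hartogs' lemma give $\Phi(0)=0$. By the sub-mean value inequality, $t^{-1}\Phi(0,t\zeta)\to-\Re\zeta$ in $L^1_{loc}(\C)$ as $t\to0$, uniformly in $\Phi$.

Suppose that (iii) fails for some small $t$. By the two-constants theorem, some limit $\Phi$ satisfies $t^{-1}\Phi(tz)\le-1-\e/2$ on a complex ball about $(0,1)$ whose radius does not depend on $t$. For small $t$ this contradicts the convergence to $-\Re\zeta$.
\end{proof}

\end{document}
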